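\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Gal}{Gal}

\title{\bf Non vanishing of theta functions\\ for all large prime moduli but two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\theta(x,\chi)$ be the theta series of an even Dirichlet character modulo a prime $p$. For fixed $x>0$, Munsch showed that $\theta(x,\chi)\ne0$ for $\gg p/\sqrt{\log p}$ characters, and a positive proportion has recently been announced at $x=1$. We prove that there is an absolute constant $p_0$ such that, for every $x>0$ and all primes $p\ge p_0$ with at most two exceptions, none of the values $\theta(x,\chi)$ vanishes. One exception can occur. We also show that, for every $p$ and uniformly in $x$, at most $O(p^{1-\delta})$ of these values vanish.
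\end{abstract}

\section{Introduction}

Dirichlet $L$-functions are expected not to vanish at the central point, and the method of mollifiers confirms this for a positive proportion of characters. The same question arises for the theta functions
$$\theta(x,\chi)=\sum_{n\ge1}\chi(n)e^{-\pi n^2x/p}\qquad(x>0),$$
where $\chi$ belongs to the group $X_p^+$ of even characters modulo a prime $p$. Louboutin \cite{Lou} conjectured that $\theta(1,\chi)\neq0$, in connection with the computation of root numbers. For composite conductors, Cohen and Zagier \cite{CZ} found cases of vanishing.

Louboutin and Munsch \cite{LM} obtained $\gg p/\log p$ non-zero values at $x=1$. For fixed $x>0$, Munsch \cite{Mun} obtained $\gg p/\sqrt{\log p}$, and de la Bret\`eche, Munsch and Tenenbaum \cite{BMT} lowered the exponent of the logarithm to $0.086\ldots+o(1)$. Harper \cite{Har} has announced a positive proportion at $x=1$. Using Galois conjugation, Bengoechea \cite{Ben} proved that $\theta(1,\chi)\ne0$ for all non-quadratic $\chi$ when $p$ is large and $(p-1)/2$ is prime.

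We obtain non vanishing for all the even characters and every real $x>0$, with a threshold that does not depend on $x$.

\begin{theorem}\label{main}
There is an absolute constant $p_0$ with the following property. Let $x>0$. For all primes $p\ge p_0$ with at most two exceptions, we have $\theta(x,\chi)\ne0$ for every $\chi\in X_p^+$.
\end{theorem}

Call $p$ \emph{exceptional} for $x$ if $\theta(x,\chi)=0$ for some $\chi\in X_p^+$. Even for such a prime, almost all the values are non-zero.

\begin{theorem}\label{uniform}
There is an absolute constant $\delta>0$ such that, uniformly for all primes $p$ and all $x>0$,
$$|\{\chi\in X_p^+:\theta(x,\chi)=0\}|\ll p^{1-\delta}.$$
\end{theorem}

Exceptional primes exist (see \cite{Deb} for a study of real zeros). If $p\equiv53\pmod{120}$, the Legendre symbol is even and equals $-1$ at $2$, $3$ and $5$. When $e^{-\pi x/p}=0.95$, the first six terms of its theta series add up to less than $-0.17$ and the others to less than $0.15$. The series is positive for large $x$, so it has a zero. Thus the optimal number of exceptions in Theorem \ref{main} is one or two. We have not been able to decide which.

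The exceptions can also be bounded explicitly in terms of the modular invariant $j(ix)$. There are none if it is transcendental. If it is algebraic, of degree $D$ and absolute logarithmic height $h$, every exceptional prime satisfies
\begin{equation}\label{explicit}
\pi p\,(x+1/x)\le D\,(h+10+12\log p).
\end{equation}

The proofs rest on a description of all the complex zeros of the theta series. At each of them, the corresponding elliptic curve is ordinary above $p$, with one of two prescribed subgroups as kernel of reduction. At a real zero this produces $p$-isogenies over a field of small degree. The product $Dh$ is then essentially at least the product of the exceptional primes. On the other hand, it is at most a small multiple of the cube of any one of them.

Section \ref{Def} collects the classical facts that we need, and Section \ref{Red} locates the zeros. The lower and upper bounds for the height occupy Sections \ref{Low} and \ref{Up}. We prove the two theorems in Sections \ref{Proof1} and \ref{Proof2}, and list some open questions in Section \ref{Open}.

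\section{Definitions and previous results}\label{Def}

The principal character gives a positive series, so from now on $p\ge5$ and $\chi\in X_p^+$ is non-principal. We write $e(y)=e^{2\pi iy}$ and $e_p(n)=e(n/p)$, regard $\Qb$ as a subfield of $\C$, and denote by $h$ the absolute logarithmic Weil height. Implied constants are absolute.

For $\tau$ in the upper half-plane $\mathbb H$, put $q=e^{\pi i\tau}$ and $\vartheta(\tau)=\sum_{n\in\Z}q^{n^2}$. Let $\lambda=16q-\cdots$ be Legendre's modular function, and set
$$\mu=\frac{\lambda(1-\lambda)}{16}\in q+q^2\Z[[q]],\qquad\text{so that}\qquad j=\frac{(1-16\mu)^3}{\mu^2}.$$
Let $\Gamma_\vartheta$ be the group generated by $\tau\mapsto\tau+2$ and $\tau\mapsto-1/\tau$. The function $\mu$ identifies $\Gamma_\vartheta\backslash\mathbb H$ with $\C^\times$. On the fundamental domain $|\Re\tau|\le1$, $|\tau|\ge1$ we have
\begin{equation}\label{mu}
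\log^+(1/|\mu(\tau)|)\le\log(1/|q|)+O(1).
\end{equation}

Put $t=e^{\pi i\tau/p}$ and $\Theta_\chi(\tau)=\sum_{n\in\Z}\chi(n)t^{n^2}$, so that $\Theta_\chi(ix)=2\theta(x,\chi)$. In the variable $z=\tau/2p$, this is a modular form of weight $1/2$, level $4p^2$ and character $\chi$ \cite{Shi}. Let $Y=Y_0(4p^2)$, with its usual model over $\Q$. We denote by $[\tau]$ the point given by $z=\tau/2p$. Through an isogeny of degree $2p$, it classifies the curve $E_\tau=\C/(\Z+\Z\tau)$ with the ordered pair of subgroups $\langle1/2p\rangle$, $\langle\tau/2p\rangle$. Their $p$-parts are
$$C_1=\langle1/p\rangle,\qquad C_2=\langle\tau/p\rangle.$$
The Fricke involution $w[\tau]=[-1/\tau]$ preserves $\mu$ and exchanges the two subgroups. By the functional equation, it also exchanges the divisors of $\Theta_\chi$ and $\Theta_{\bar\chi}$.

Let $Z_\chi\subset Y$ be the set of zeros of $\Theta_\chi$, and let $V_\chi=Z_\chi\cap Z_{\bar\chi}$. Then $wV_\chi=V_\chi$. If $\theta(x,\chi)=0$, complex conjugation shows that $[ix]\in V_\chi$, and so $\theta(1/x,\chi)=0$ too. The function
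$$\Phi_\chi=\big(\Theta_\chi(\tau)/\vartheta(\tau/p)\big)^{p-1}$$
is regular on $Y$, and its expansion in $t$ has coefficients in $\Z[\chi]$. Hence the points of $Z_\chi$ are algebraic, and
\begin{equation}\label{galois}
\sigma Z_\chi=Z_{\sigma\chi},\qquad\sigma V_\chi=V_{\sigma\chi}\qquad(\sigma\in\Gal(\Qb/\Q)).
\end{equation}
Galois conjugation of theta values goes back to \cite{CZ,Ben}.

We shall use Pazuki's inequality \cite[Theorem 1.1]{Paz}: if two elliptic curves over $\Qb$ are linked by an isogeny of degree $Q$, their invariants satisfy
\begin{equation}\label{pazuki}
|h(j_1)-h(j_2)|\le10+12\log Q.
\end{equation}
Playing a lower bound for the height, coming from isogenies, against an upper bound coming from the cusps is also the strategy of Bilu and Parent \cite{BP} for rational points of split Cartan modular curves.

\section{Reduction of the zeros modulo $p$}\label{Red}

\subsection{Upper bound for the number of zeros}

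\begin{lemma}\label{count}
The form $\Theta_\chi$ has at most $(p^2-1)/4-4$ zeros on $Y$, counted with multiplicity. If equality holds, then $\sum_{k\bmod p}\chi(k)e_p(ak^2)\ne0$ whenever $p\nmid a$.
\end{lemma}

\begin{proof}
The group $\Gamma_0(4p^2)$ has index $6p(p+1)$ and no elliptic points, so the divisor of $\Theta_\chi$ has degree $p(p+1)/4$. There are $p+1$ cusps $z=a/c$ with $c\equiv2\pmod4$, at which $\vartheta(2z)$ has order $1/4$ or $p^2/4$. At the other cusps it has order $0$. The character $\chi$ is trivial on parabolic elements, so $\Theta_\chi/\vartheta(2z)$ has integral order at every cusp. Therefore $\Theta_\chi$ has order at least $1/4$ at the first $p+1$ cusps, and integral order at the others.

Now $\Theta_\chi$ vanishes at $a/c$ if and only if the periodic function $\chi(n)e(an^2/c)$ has mean zero. This holds for $c=1$ and $c=4$ by the Chinese remainder theorem. Applying $w$ to $\Theta_{\bar\chi}$, it also holds for $c=4p^2$ and $c=p^2$. The cusps thus account for at least $(p+1)/4+4$ of the degree. In the case of equality, $\Theta_\chi$ cannot vanish at $a/p$.
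\end{proof}

\subsection{Derivatives of $\vartheta$ modulo $p$}

In the rest of this section, $\vartheta$ and $\lambda$ are evaluated at $\tau/p$, so they are power series in $t$. Put $\partial=t\,d/dt$, and let a prime denote $d/d\lambda$. We have the classical identities
$$\partial\lambda=\vartheta^4\lambda(1-\lambda),\qquad\vartheta^2=\sum_{k\ge0}\binom{2k}k^2\Big(\frac\lambda{16}\Big)^k,\qquad\big(\lambda(1-\lambda)(\vartheta^2)'\big)'=\frac{\vartheta^2}4.$$
By Lucas' theorem, $H(\lambda)\vartheta^{2(p-1)}\equiv1\pmod p$, where $H=\sum_k\binom{(p-1)/2}k^2\lambda^k$ is the Hasse polynomial. Its $(p-1)/2$ roots modulo $p$ are simple, differ from $0$ and $1$, and are the supersingular values of $\lambda$ \cite[V.4]{Sil}. Let
$$\Omega=\{\alpha\in\overline\F_p:\alpha(1-\alpha)H(\alpha)\ne0\}.$$
The first part of the next lemma is an explicit instance of the theory of the operator $\partial$ on modular forms modulo $p$ (see \cite{KatzTheta}).

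\begin{lemma}\label{deriv}
For $1\le m\le(p-3)/2$ we have $\partial^m\vartheta\equiv\vartheta^{4m+1}r_m(\lambda)\pmod p$, where $r_m\in\F_p(\lambda)$ is regular on $\Omega$ and has exactly $m(p+1)/2-2$ zeros there, counted with multiplicity. For $m\ne m'$ in this range,
$$\sum_{\alpha\in\Omega}\min(\ord_\alpha r_m,\ord_\alpha r_{m'})\le mm'.$$
\end{lemma}

\begin{proof}
Put $u=\partial\vartheta/\vartheta^5=\lambda(1-\lambda)\vartheta'/\vartheta$. The differential equation becomes
\begin{equation}\label{riccati}
\lambda(1-\lambda)u'=\tfrac18\lambda(1-\lambda)-2u^2.
\end{equation}
Hence $\partial^m\vartheta=\vartheta^{4m+1}P_m(\lambda,u)$, where $P_1=u$ and
$$P_{m+1}=(4m+1)uP_m+\lambda(1-\lambda)\frac{\partial P_m}{\partial\lambda}+\Big(\frac{\lambda(1-\lambda)}8-2u^2\Big)\frac{\partial P_m}{\partial u}.$$
By induction, $P_m$ has total degree $m$ and $P_m(0,u)=1\cdot3\cdots(2m-1)u^m$. Moreover, for $m\ge2$, the coefficient of $\lambda$ in $P_m(\lambda,0)$ is $1/8$. Eisenstein's criterion at $\lambda=0$ shows that $P_m$ is irreducible of degree $m$ over $\overline\F_p$.

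Modulo $p$ we have $u\equiv r_1:=\lambda(1-\lambda)H'/(2H)$. We take $r_m=P_m(\lambda,r_1)$, so that
$$r_{m+1}=(4m+1)r_1r_m+\lambda(1-\lambda)r_m'.$$
At each root of $H$, the function $r_1$ has a simple pole, so $r_m$ has a pole of order $m$. At infinity $r_1\sim\lambda/4$, and the recursion gives $r_m\sim(\lambda/4)^m$. Thus $r_m$ has $m(p+1)/2$ poles. By \eqref{riccati}, $r_1$ has simple zeros at $0$ and $1$, and the recursion preserves this property. All the remaining zeros lie in $\Omega$.

Finally, $\min(\ord_\alpha r_m,\ord_\alpha r_{m'})$ is at most the intersection multiplicity of $P_m=0$ and $P_{m'}=0$ at $(\alpha,r_1(\alpha))$. These are distinct irreducible curves, so B\'ezout's theorem gives the last assertion.
\end{proof}

\subsection{Location of the zeros}

\begin{proposition}\label{zeros}
Let $v$ be any place of $\Qb$ above $p$. Define $1\le m\le(p-3)/2$ by $\chi(n)\equiv n^{2m}\pmod v$.
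\begin{enumerate}
\item[(i)] If $[\tau]\in Z_\chi$, then $E_\tau$ has good ordinary reduction at $v$, and the kernel of reduction on $E_\tau[p]$ is $C_1$ or $C_2$.
\item[(ii)] We have $\sum_{k\bmod p}\chi(k)e_p(ak^2)\ne0$ for $p\nmid a$.
\item[(iii)] We have $|\mu(V_\chi)|\le m(p+1)/2$. If $\chi'$ corresponds to $m'\ne m$, then $|V_\chi\cap V_{\chi'}|\le2mm'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $\Qb$ in $\C_p$ by means of $v$. The function $\lambda=\lambda(2z)$ is a coordinate on $X_0(4)$. Consider the affinoid
$$U^*=\{|\lambda|\le1,\ |1-\lambda|=|H(\lambda)|=1\},$$
which consists of the disc $|\lambda|<1$ and of the union $U$ of the residue discs above $\Omega$. The canonical (that is, multiplicative) subgroup of order $p^2$ defines an analytic section $s$ of $X_0(4p^2)\to X_0(4)$ over $U^*$. On the disc $|\lambda|<1$ it is given by the Tate curve, and it preserves expansions in $t$ \cite{KatzP}. The curves parametrized by $s(U)$ are ordinary, with kernel of reduction $C_1$. On $ws(U)$ the kernel is $C_2$. In particular these two sets are disjoint.

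The reduction of $U^*$ is irreducible. Hence the supremum norm and the reduction of the analytic function $\Phi_\chi\circ s$ can be read from its expansion in $t$. Since $\Theta_\chi\equiv\partial^m\vartheta\pmod v$, the norm is $1$ and the reduction is $H^{-2m}r_m^{p-1}$. By Weierstrass preparation, $\Theta_\chi$ has exactly $\ord_\alpha r_m$ zeros in the image under $s$ of the disc above $\alpha\in\Omega$.

Lemma \ref{deriv} now gives $m(p+1)/2-2$ zeros in $s(U)$. The character $\bar\chi$ corresponds to $(p-1)/2-m$, so $\Theta_\chi$ has $((p-1)/2-m)(p+1)/2-2$ zeros in $ws(U)$. The total is $(p^2-1)/4-4$. By Lemma \ref{count} there are no other zeros, and (i) and (ii) follow.

The set $V_\chi$ is stable under $w$, so it is the union of $V_\chi\cap s(U)$ and of its image under $w$. The same holds for $V_\chi\cap V_{\chi'}$. As $\mu\circ w=\mu$, (iii) follows from Lemma \ref{deriv}.
\end{proof}

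\begin{lemma}\label{degree}
If $p$ is exceptional for $x$, then $\mu(ix)$ has degree at most $p^2/8$ over $\Q$.
\end{lemma}

\begin{proof}
Let $\theta(x,\chi)=0$, with $\chi$ of order $d$. By \eqref{galois}, the conjugates of $\mu(ix)$ lie in the sets $\mu(V_\psi)$ with $\psi$ of order $d$, and these sets all have the same size. There are at most $d/2$ of them, since $V_\psi=V_{\bar\psi}$. One of the characters $\psi$ has $m=(p-1)/2d$, so the common size is at most $(p^2-1)/4d$.
\end{proof}

\section{Lower bound for the height}\label{Low}

Suppose that $x$ has an exceptional prime. Then $K=\Q(j(ix))$ is a real number field, whose degree we denote by $D$. Choose a model $E$ of $E_{ix}$ over $K$, with rational $2$-torsion if $x=1$. Complex conjugation acts on $E(\C)=\C/(\Z+ix\Z)$ as the usual conjugation, up to sign. Its two eigenlines in $E[p]$ are therefore $C_1$ and $C_2$.

\begin{lemma}\label{cartan}
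If $p$ is exceptional for $x$, the set $\{C_1,C_2\}$ is stable under $\Gal(\Qb/K)$.
\end{lemma}

\begin{proof}
Let $\theta(x,\chi)=0$. The kernels of reduction at the places above $p$ form a non-empty Galois stable set. It is contained in $\{C_1,C_2\}$ by Proposition \ref{zeros}. We may assume that it has only one element and, replacing $x$ by $1/x$ if necessary, that this element is $C_1$.

Suppose that some $\sigma$ moves $C_2$. The commutator of $\sigma$ with complex conjugation acts on $E[p]$ as a non-trivial unipotent element fixing $C_1$. Its sixth power $\upsilon$ does so too, and it fixes $E[2]$ and all roots of unity. The orbit of $[ix]$ under $\upsilon$ therefore consists of the points $[ix+2b]$ with $b\bmod p$. By \eqref{galois}, they all lie in $Z_\chi$. This is absurd, because
$$\sum_{b\bmod p}e_p(-b)\Theta_\chi(ix+2b)=p\sum_{n\equiv\pm1\ (p)}e^{-\pi n^2x/p}>0.\qedhere$$
\end{proof}

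\begin{proposition}\label{lower}
If $Q$ is a product of $k\ge1$ distinct primes, all exceptional for $x$, then
$$2\pi Q\,(x+1/x)\le2^kD\,\big(h(j(ix))+10+12\log Q\big).$$
\end{proposition}

\begin{proof}
Choose $C_1$ or $C_2$ for each of the primes, and take the quotient of $E$ by the sum of these subgroups. By Lemma \ref{cartan}, the invariants $j'$ of the $2^k$ quotients are the roots of a monic polynomial over $K$. Hence $\sum\log^+|j'|\le D\sum h(j')$. Two of the roots are $j(iQx)$ and $j(ix/Q)=j(iQ/x)$, and $j(iy)\ge e^{2\pi y}$ for all $y>0$. We conclude by \eqref{pazuki}.
\end{proof}

The case $k=1$ is \eqref{explicit}.

\section{Upper bounds for the height}\label{Up}

Throughout this section $\theta(x,\chi)=0$, where $\chi$ has order $d$ and modulus $p$. We put $\mu_0=\mu(ix)$.

\subsection{Expansions at the cusps}

Set $c_{\chi,\infty}(n)=\chi(n)$ and
$$c_{\chi,a}(n)=\frac1{\sqrt p}\sum_{k\bmod p}\chi(k)e_p(ak^2+kn)\quad(a\in\F_p),\qquad F_{\chi,a}(t)=\sum_{n\in\Z}c_{\chi,a}(n)t^{n^2}.$$
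The coefficients are even and $p$-periodic in $n$, and $|c_{\chi,a}(n)|\le2$ by Weil's bound. For $a\in\{0,\infty\}$ they are proportional to a character. In these two cases $F_{\chi,a}$ has no complex zero with $0<|t|\le1/e$, and no non-archimedean zero with $0<|t|<1$.

For $a\in\F_p^\times$, the number $|c_{\chi,a}(0)|$ depends only on whether $a$ is a square. With $a'$ a non-square, put
$$B_\chi=p^2|c_{\chi,1}(0)c_{\chi,a'}(0)|^2.$$
This is an algebraic integer, and $\sigma B_\chi=B_{\sigma\chi}$ for every $\sigma$. By Proposition \ref{zeros}(ii),
\begin{equation}\label{B}
0<B_\chi\le16p^2,\qquad|c_{\chi,a}(0)|\ge B_\chi/8p^2\quad(a\in\F_p^\times).
\end{equation}

\begin{lemma}\label{cusps}
\begin{enumerate}
\item[(i)] If $\mu(\tau)\in\mu(V_\psi)$, then for some $a$ the series $F_{\psi,a}$ and $F_{\bar\psi,a}$ have a common zero $t_0$ with $t_0^p=e^{\pi i\tau}$.
\item[(ii)] If $v$ is an $\ell$-adic valuation of $\Qb$ with $v(\mu_0)>0$, then for some $a\in\F_p^\times$ the series $F_{\chi,a}$ has a zero $t_0\in\C_\ell$ with $p\,v(t_0)=v(\mu_0)$.
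\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in\F_p\cup\{\infty\}$ and $b\in\F_p$, put $A_{a,b}(\tau)=F_{\psi,a}(e_p(b)t)/\vartheta(\tau)$. The substitution $\tau\mapsto\tau+2$ replaces $b$ by $b+1$. By Poisson summation, $\tau\mapsto-1/\tau$ replaces the coefficients $c_{\psi,a}(n)e_p(bn^2)$ by their normalized Fourier transform modulo $p$. Completing the square, we find that up to non-zero constant factors it acts on the indices by
$$(\infty,b)\leftrightarrow(b,0),\qquad(a,b)\mapsto(4ab^2-b,\,-1/4b)\quad(a\ne\infty,\ b\ne0).$$
These permutations do not depend on $\psi$. Since $A_{\infty,0}=\Theta_\psi/\vartheta$, we get (i).

Now take $\psi=\chi$. The product $\prod A_{a,b}$ is invariant under $\Gamma_\vartheta$ up to sign. It is holomorphic on $\mathbb H$ and at $q=0$, and meromorphic at the other cusp. Its square is therefore a polynomial $\Pi(\mu)$, and $\Pi(\mu_0)=0$. The relation $\prod A_{a,b}^2=\Pi(\mu)$ is an identity between power series in $t$ whose coefficients lie in a number field and have bounded denominators. It remains true on the open unit disc of $\C_\ell$. Since $\mu\in q+q^2\Z[[q]]$, the value $\mu_0$ is taken at some $q$ with $v(q)=v(\mu_0)$. Evaluating at a $p$-th root of $q$ gives (ii).
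\end{proof}

\subsection{The finite places}

\begin{lemma}\label{finite}
We have $v(\mu_0)\le p\,v(B_\chi)$ at every finite place $v$. If $p$ is sufficiently large and $x$ has two further exceptional primes $p''>p'>p$, then $1/\mu_0$ is an algebraic integer.
\end{lemma}

\begin{proof}
Suppose that $v(\mu_0)>0$, where $v$ lies above $\ell$ and $v(\ell)=1$. Then $v(j(ix))<0$, so $\ell$ is not exceptional, by Proposition \ref{zeros}(i). With $a$ and $t_0$ as in Lemma \ref{cusps}(ii), write $\sqrt p\,F_{\chi,a}=\sum_{n\ge0}b_nt^{n^2}$. The $b_n$ are integers of the $p(p-1)$-th cyclotomic field. The ramification index $\varepsilon$ of $\ell$ in this field is the same as in the $(p-1)$-th cyclotomic field, so $\varepsilon<p$.

The minimum of $v(b_n)+n^2v(t_0)$ is attained at two indices $n<n'$. By parity and periodicity, both are at most $(p-1)/2$. Also $v(b_n)\le v(b_0)\le v(B_\chi)$. Hence
\begin{equation}\label{slope}
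v(\mu_0)=\frac{p\,k}{\varepsilon(n'-n)(n'+n)},\qquad k\in\Z,\quad1\le k\le\varepsilon\,v(B_\chi).
\end{equation}
This proves the first assertion. Taking the norm of $B_\chi$ from the $(p-1)$-th cyclotomic field, we get $\ell^k\le(16p^2)^p$, so $k\ll p\log p$.

The denominator in \eqref{slope} is prime to $p$. Thus every exceptional prime divides the numerator of the rational number $v(\mu_0)$. With two further exceptional primes we get $p'p''\mid k$, which is impossible for large $p$.
\end{proof}

\subsection{The infinite places}

For $\psi$ of order $d$ and $a\in\F_p^\times$, let $J(\psi,a)$ be the sum of $\log(1/(e|t|))$ over the common zeros of $F_{\psi,a}$ and $F_{\bar\psi,a}$ with $0<|t|<1/e$. Since $4\sum_{n\ge1}e^{-n^2}<1.6$, Jensen's formula and \eqref{B} give
\begin{equation}\label{jensen}
J(\psi,a)\le\log\Big(1+\frac{1.6}{|c_{\psi,a}(0)|}\Big)\le\beta_\psi:=\log\frac{32p^2}{B_\psi}.
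\end{equation}
The product of the $B_\psi$ is a positive integer, so
\begin{equation}\label{beta}
\sum_{\psi\text{ of order }d}\beta_\psi\ll\varphi(d)\log p.
\end{equation}
By \eqref{mu} and Lemma \ref{cusps}(i), we have $\log^+(1/|\sigma\mu_0|)\le p(1+\beta_{\sigma\chi})+O(1)$ for every $\sigma$. Averaging over $\sigma$, and using Lemma \ref{finite} and \eqref{B} at the finite places, we obtain
\begin{equation}\label{height}
h(j(ix))\le3h(1/\mu_0)+O(1)\ll p\log p.
\end{equation}
Together with Lemma \ref{degree} and Proposition \ref{lower}, this already excludes four large exceptional primes. To exclude three we must remove the logarithm and control the constant. We do so by showing that $F_{\psi,a}$ and $F_{\bar\psi,a}$ rarely share a small zero.

\begin{lemma}\label{ST}
Let $\psi\in X_p^+$ be non-real, and put $X(a)=\big||c_{\psi,a}(1)|-|c_{\bar\psi,a}(1)|\big|$. There is an absolute $\eta>0$ such that, for all $y\ge0$,
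$$|\{a\in\F_p^\times:X(a)\le y\}|\le\big(4y/\pi+O(p^{-\eta})\big)p.$$
\end{lemma}

\begin{proof}
Note that $p\ge7$. With $s=1/a$ and $f(k)=k^2+k$, we have
$$\sqrt p\,|c_{\psi,a}(1)|=\Big|\sum_k\psi(k)e_p(sf(k))\Big|.$$
Up to sign, this sum is the trace function of the Fourier transform $\mathcal F_\psi$ of $f_*\mathcal L_\psi$. The sheaf $f_*\mathcal L_\psi$ is tame of rank two. It is geometrically irreducible, since $\mathcal L_{\psi(k)}\not\simeq\mathcal L_{\psi(-1-k)}$. Its finite singularities are pseudoreflections at $0$ and $-1/4$, with characters $\psi$ and the quadratic character $\phi$.

By Laumon's theory \cite[\S\S7.3, 7.4, 7.9]{KatzE}, $\mathcal F_\psi$ is lisse of rank two on $\mathbb G_m$, geometrically irreducible, pure of weight one and tame at $0$. The inertia group at infinity acts on it through two characters, whose ratio is
$$\rho_\psi=\mathcal L_{\psi\phi}\otimes\mathcal L_{e_p(-s/4)}.$$

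The projective geometric monodromy group contains an element of order $p$, so it is not $A_4$, $S_4$ or $A_5$. Suppose that it normalizes a torus. The image of inertia at infinity is abelian and contains an element of order $p$, so it lies in that torus. Irreducibility then gives a connected \'etale double cover of $\mathbb G_m$ unramified at infinity, which does not exist. Hence the group is $\mathrm{PGL}_2$. As $\psi$ is non-real, $\rho_{\bar\psi}\ne\rho_\psi^{\pm1}$. By Goursat's lemma, the joint projective monodromy group of $\mathcal F_\psi$ and $\mathcal F_{\bar\psi}$ is $\mathrm{PGL}_2\times\mathrm{PGL}_2$.

The sheaves attached to the representations of this group are tame at $0$ and have slopes at most $1$ at infinity. Deligne's theorem \cite{Del} gives, for $(k,l)\ne(0,0)$,
$$\sum_{a\ne0}U_{2k}\big(\tfrac12|c_{\psi,a}(1)|\big)\,U_{2l}\big(\tfrac12|c_{\bar\psi,a}(1)|\big)\ll(k+1)(l+1)\sqrt p,$$
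where the $U_n$ are the Chebyshev polynomials of the second kind. By the Erd\H os--Tur\'an--Koksma inequality, the two absolute values are distributed like independent variables of density $\pi^{-1}\sqrt{4-u^2}$ on $[0,2]$, with a power saving in the discrepancy for rectangles. This density is at most $2/\pi$, so the strip $|u-u'|\le y$ has measure at most $4y/\pi$. Covering the strip by rectangles of width $p^{-\eta}$, with $\eta$ small enough, gives the lemma.
\end{proof}

\begin{proposition}\label{upper}
Let $M=\sum\log^+(1/|\mu'|)$, the sum being over the conjugates $\mu'$ of $\mu_0$. Then $M\le(3/8+o(1))p^3$ as $p\to\infty$, uniformly in $x$.
\end{proposition}

\begin{proof}
Let $\Psi$ be a set of representatives of the characters of order $d$ up to complex conjugation, so that $|\Psi|\le p/4$. Write each conjugate as $\mu(\tau)$ with $\tau$ in the fundamental domain. Lemma \ref{cusps}(i) attaches to it a triple $(\psi,a,t_0)$ with $\psi\in\Psi$, and $t_0$ determines the conjugate. By \eqref{mu} and Lemma \ref{degree},
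$$M\le\frac{p^2}8\,(p+O(1))+p\sum_{\psi\in\Psi}\sum_{a\in\F_p^\times}J(\psi,a).$$
It suffices to bound the double sum by $p^2/4+o(p^2)$. For $d=2$ it is $O(p\log p)$, by \eqref{jensen} and \eqref{beta}. Let $d\ge3$, and note that $|c_{\bar\psi,a}(0)|=|c_{\psi,-a}(0)|$.

Suppose that $p\equiv3\pmod4$. By orthogonality, the mean of $|c_{\psi,a}(0)|^2$ over $a\ne0$ is $2$. Since $-1$ is not a square, $|c_{\psi,a}(0)|^2+|c_{\bar\psi,a}(0)|^2=4$. Applying \eqref{jensen} to $\psi$ or $\bar\psi$, we get $J(\psi,a)\le\log(1+1.6/\sqrt2)<1$, as required.

Suppose that $p\equiv1\pmod4$. Then $c_{\psi,a}(0)=\zeta c_{\bar\psi,a}(0)$ with $|\zeta|=1$. The series $(F_{\psi,a}-\zeta F_{\bar\psi,a})/2t$ has a constant term of modulus at least $X(a)$. On $|t|=1/e$, its other terms add up to at most $4\sum_{n\ge2}e^{1-n^2}<\pi/12$. Jensen's formula gives
$$J(\psi,a)\le\log\Big(1+\frac{\pi}{12X(a)}\Big).$$
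By Lemma \ref{ST} and partial summation, the $a$ with $X(a)>p^{-\eta}$ contribute, for each $\psi$, at most
$$p\Big(\int_0^1\log\Big(1+\frac1{3y}\Big)dy+o(1)\Big)=p\Big(\frac43\log\frac43+\frac13\log3+o(1)\Big)<p.$$
For the $O(p^{1-\eta})$ other values of $a$ we use \eqref{jensen}. By \eqref{beta}, their total contribution over all $\psi$ is $O(p^{2-\eta}\log p)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{Proof1}

Suppose that $x$ has three exceptional primes $p<p'<p''$, with $p$ large, and put $Q=pp'p''>p^3$. Let $N$ be the degree of $\mu_0=\mu(ix)$. Then $D\le N\le p^2/8$ by Lemma \ref{degree}. By Lemma \ref{finite}, $1/\mu_0$ is an algebraic integer, so $Nh(\mu_0)=M$. Propositions \ref{lower} and \ref{upper} give
$$4\pi Q\le8N\big(3h(\mu_0)+O(\log Q)\big)=24M+O(p^2\log Q)\le(9+o(1))\,Q.$$
Since $4\pi>9$, this is impossible once $p$ exceeds an absolute constant.\qed

\section{Proof of Theorem \ref{uniform}}\label{Proof2}

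If many characters vanish at $x$, Proposition \ref{zeros}(iii) forces the point $[ix]$ to have small degree. The vanishing characters then contain a large Galois orbit, over which we can evaluate a mollified first moment. The error terms are treated by a fourth moment argument in the style of Burgess \cite{Bur} and Karatsuba. In this section $q$ denotes a modulus.

\subsection{A complete character sum}

We need the following variant of the estimates in \cite{Bur}.

\begin{lemma}\label{complete}
Let $\xi$ be a character modulo $q$, of conductor $q^*$. For integers $a_1,\dots,a_4$, put
\begin{gather*}
f_1=(u-a_1)(u-a_2),\qquad f_2=(u-a_3)(u-a_4),\\
\Delta=a_1+a_2-a_3-a_4,\qquad\Delta'=a_1-a_2+a_3-a_4,
\end{gather*}
and $G=\lcm((q,\Delta),(q,\Delta'))$. Then, with $C$ absolute and $\omega(q)$ the number of prime factors of $q$,
$$\Big|\sum_{u\bmod q}\xi(f_1(u))\bar\xi(f_2(u))\Big|\le C^{\omega(q)}q\,(G/q^*)^{1/6}.$$
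\end{lemma}

\begin{proof}
By multiplicativity and periodicity, we may assume that $q=q^*=\ell^k$. Let $\ell^i$ be the greatest common divisor of $q$ and the coefficients of $f_1-f_2$, so that $\ell^i\le G$. We may assume that $i<k$. Write $f_1=f_2+\ell^if$, where $\deg f\le1$ and $f\not\equiv0\pmod\ell$. The summand is $\xi(1+\ell^if/f_2)$ when $\ell\nmid f_1(u)f_2(u)$, and zero otherwise.

If $k-i=1$, we have a multiplicative ($i=0$) or additive ($i>0$) character sum modulo $\ell$. Weil's bound gives $O(q\ell^{-1/2})$, unless $i=0$ and $f_1/f_2$ is a square modulo $\ell$. In that case $a_1\equiv a_2$ and $a_3\equiv a_4$, so $G=q$ and the trivial bound suffices.

If $k-i\ge2$, put $r=\lfloor(k-i)/2\rfloor\ge(k-i)/3$, $s=k-i-r$ and $W=f'f_2-ff_2'$. Replacing $u$ by $u+\ell^sy$ multiplies the summand by $\xi(1+\ell^{i+s}yW/f_1f_2)$. The average over $y$ vanishes unless $\ell^r\mid W(u)$. The polynomial $W$ has degree at most $2$, and the $\ell$-part of its content divides $2$. The condition therefore holds for a proportion $O(\ell^{-r/2})$ of the residues $u$.
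\end{proof}

\subsection{Reduction to a large Galois orbit}

Suppose that Theorem \ref{uniform} is false. Then there is a sequence of pairs $(p,x)$, with $p\to\infty$ and $x\ge1$, for which $p^{1-o(1)}$ characters vanish. By the divisor bound, there is an order $d=p^{1-o(1)}$ such that a proportion $\rho=p^{-o(1)}$ of the characters of order $d$ vanish at $x$.

Let $I$ be the number of conjugates of the point $[ix]$. By \eqref{galois} and double counting, each $V_\psi$ with $\psi$ of order $d$ contains exactly $\rho I$ of them. The first $R=\lceil2/\rho\rceil$ positive integers $n_1,\dots,n_R$ prime to $d$ are at most $p^{o(1)}$. Fix a place above $p$, and let $\psi_i$ be the character, of order $d$, corresponding to $m_i=n_i(p-1)/2d=p^{o(1)}$. Inclusion--exclusion gives
$$I\ge R\rho I-\sum_{i<k}|V_{\psi_i}\cap V_{\psi_k}|.$$
Hence $I\le2\sum_{i<k}m_im_k=p^{o(1)}$ by Proposition \ref{zeros}(iii). Since $D\le I$, it follows from \eqref{explicit} and \eqref{height} that $x\ll I\log p$. Thus
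$$A:=\sqrt{p/x}=p^{1/2+o(1)}.$$

Fix a vanishing character $\chi$ of order $d$, and write $\chi(n)=e(\ind(n)/d)$. Let $\mathcal G$ be the image in $(\Z/d\Z)^\times$ of the Galois stabilizer of $[ix]$. It has index at most $I$, and $\theta(x,\chi^b)=0$ for all $b\in\mathcal G$. Put
$$\nu(u)=\frac1{|\mathcal G|}\sum_{b\in\mathcal G}e(bu/d),\qquad\text{so that}\qquad\sum_{u\bmod d}|\nu(u)|^2=\frac d{|\mathcal G|}=p^{o(1)}.$$
If $(u,d)=g$ and $q=d/g$, expansion in multiplicative characters gives
\begin{equation}\label{nu}
\nu(u)=\frac1{\varphi(q)}\sum_\xi\gamma(\bar\xi)\,\xi(u/g).
\end{equation}
Here $\xi$ runs over the at most $I$ characters modulo $q$ that are trivial on $\mathcal G$. The Gauss sum satisfies $|\gamma(\bar\xi)|\le\sqrt{q^*}$, where $q^*$ is the conductor of $\xi$.

\subsection{The mollified first moment}

Let $L=p^{1/12}$. Let $m$ run over the products $\ell_1\ell_2$ of primes with $A/L<\ell_1\le2A/L$ and $L<\ell_2\le2L$. Averaging $\theta(x,\chi^b)\sum_m\bar\chi^b(m)$ over $b\in\mathcal G$, we get
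\begin{equation}\label{moment}
\sum_m\ \sum_{n\ge1,\ p\nmid n}e^{-\pi n^2/A^2}\,\nu(\ind(n/m))=0.
\end{equation}
We have $A<m\le4A$. For each $m$, the terms with $m\mid n$ therefore have a total real part of at least $e^{-16\pi}/2$, because $n=m$ dominates. Altogether they contribute at least $p^{1/2-o(1)}$. We show that the other terms are smaller by a power of $p$. Those with $n>A\log p$ are negligible.

We use two counting estimates. First, let $p^{1/12}\le X<p$, and let $T(\psi)$ be the sum of $\psi(n)$ over a fixed subset of $[1,X]$. Orthogonality and the divisor bound give $\sum_{\psi\bmod p}|T(\psi)|^{24}\le X^{24}p^{o(1)}$. By H\"older's inequality, for $g\mid d$,
\begin{equation}\label{sparse}
\frac1g\sum_{\psi^g=1}|T(\psi)|^r\le X^rg^{-r/24}p^{o(1)}\qquad(r=2,4).
\end{equation}
Second, a class modulo $p$ contains $O(1+X^2/p)$ reduced fractions with numerator and denominator in $[1,X]$. Indeed, consecutive ones span with the origin non-overlapping triangles of area at least $p/2$. Hence $\ind$ is at most $p^{o(1)}$-to-one on the fractions of height at most $p^{1/2+o(1)}$.

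We sort the terms with $m\nmid n$ according to $g=(\ind(n/m),d)$, which takes $p^{o(1)}$ values.

\medskip\noindent\emph{Terms with $g>p^{1/20}$.}
According as $(n,m)=1$, $\ell_1$ or $\ell_2$, put $X=A$, $L$ or $A/L$. The reduced fraction $n/m$ has height at most $Xp^{o(1)}$, and each fraction occurs $O(A/X)$ times. By \eqref{sparse} with $r=2$, at most $X^2p^{-1/240+o(1)}$ fractions occur. By the Cauchy--Schwarz inequality and the mean square of $\nu$, these terms contribute at most $p^{1/2-1/480+o(1)}$.

\medskip\noindent\emph{Terms with $g\le p^{1/20}$ and $\ell_1\mid n$.}
There are at most $ALp^{o(1)}$ of them, and each is at most $p^{-19/40+o(1)}$ by \eqref{nu}. Their total is $O(p^{1/4})$.

\medskip\noindent\emph{Terms with $g\le p^{1/20}$ and $\ell_1\nmid n$.}
Fix $g$ and a character $\xi$ in \eqref{nu}. Put $\Xi(u)=\xi(u/g)$ if $g\mid u$, and $\Xi(u)=0$ otherwise. We claim that
\begin{equation}\label{fourth}
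\sum_{u\bmod d}\Big|\sum_{\ell_2}\Xi(u-\ind\ell_2)\Big|^4\le L^4q\,(q^*)^{-1/6}p^{o(1)}.
\end{equation}
Expand the fourth power, and let $a_1,\dots,a_4$ be the indices of the four primes. The sum over $u$ is zero unless the $a_i$ are congruent modulo $g$. In that case we apply Lemma \ref{complete} to the shifts $(a_i-a_1)/g$. It bounds the sum by $p^{o(1)}q(G/q^*)^{1/6}$, where now $G=\lcm((d,\Delta),(d,\Delta'))$.

Write $G=G_1G_2$, with $G_1\mid\Delta$ and $G_2\mid\Delta'$ coprime, and let $T(\psi)=\sum_{\ell_2}\psi(\ell_2)$. For given $G_1$ and $G_2$, the number of quadruples satisfying these two conditions is
$$\frac1G\sum_{\alpha^{G_1}=1}\ \sum_{\beta^{G_2}=1}T(\alpha\beta)T(\alpha\bar\beta)T(\bar\alpha\beta)T(\bar\alpha\bar\beta)\le\frac1G\sum_{\psi^G=1}|T(\psi)|^4.$$
By \eqref{sparse}, this is at most $L^4G^{-1/6}p^{o(1)}$. Summing over $G_1$ and $G_2$ proves \eqref{fourth}.

The fractions $n/\ell_1$ are reduced, and there are at most $p^{11/12+o(1)}$ of them. By H\"older's inequality and \eqref{fourth}, the contribution of $g$ and $\xi$ is at most
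$$p^{o(1)}\,\frac{\sqrt{q^*}}q\;p^{11/16}\,L\,q^{1/4}(q^*)^{-1/24}\le p^{37/48+o(1)}q^{-7/24}\le p^{1/2-1/160+o(1)},$$
since $q\ge p^{19/20-o(1)}$. There are $p^{o(1)}$ pairs $(g,\xi)$.

\medskip
The left-hand side of \eqref{moment} thus has positive real part for large $p$. This contradiction proves Theorem \ref{uniform}.\qed

\section{Open questions}\label{Open}

If $p<p'$ are both exceptional for $x$, then Proposition \ref{lower}, Lemma \ref{degree} and \eqref{height} give $p'(x+1/x)\ll p^2\log p$. This does not rule out two primes of comparable size.

\begin{question}
Does Theorem \ref{main} hold with a single exception?
\end{question}

The examples in the introduction come from a change of sign, which is specific to real characters. A negative answer to the next question would replace the bound in Theorem \ref{uniform} by $1$.

\begin{question}
Can $\theta(x,\chi)$ vanish for some $x>0$ and some non-real $\chi\in X_p^+$?
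\end{question}

We have not treated odd characters. Their theta series have weight $3/2$, and the sets $s(U)$ and $ws(U)$ no longer account for all the zeros.

\begin{question}
Do Theorems \ref{main} and \ref{uniform} hold for odd characters?
\end{question}

\end{document}
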